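\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Non-uniqueness for the forced Muskat problem]{Non-uniqueness of Lipschitz solutions to the forced Muskat problem in the stable regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension there is a bounded force, singular at a single point of space-time, for which the stable Muskat equation has a continuum of solutions with zero initial data. These solutions are smooth for positive time and bounded in $\dot W^{1,\infty}(\R^d)\cap \dot H^{1+\frac d2}(\R^d)$.
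\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem governs the interface between two fluids that filter through a porous medium without mixing. When the denser fluid is underneath, the interface solves a nonlocal parabolic equation, which is uniformly parabolic as long as the slope is bounded. This paper asks whether a bound on the slope is enough to determine the solution.

We first recall the model. Two fluids of equal viscosity and of densities $\rho_1<\rho_2$ occupy the regions
\[
\Omega_1(t)=\{(x,y)\in\R^d\times\R:\ y>f(t,x)\},\qquad \Omega_2(t)=\{(x,y):\ y<f(t,x)\}.
\]
We allow a prescribed vertical body force $\Phi(t,x)e_y$. The density $\rho$, the velocity $v$ and the pressure $P$ then satisfy
\[
\partial_t\rho+\dv(\rho v)=0,\qquad \dv v=0,\qquad v+\nabla P+\rho e_y=\Phi(t,x)e_y .
\]
The field $\Phi e_y$ is divergence free, so it is simply added to the velocity. After a normalization of the density jump, the contour equation of C\'ordoba and Gancedo \cite{CG} becomes
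\begin{equation}\label{E1}
\partial_tf=\cN(f)+\Phi,\qquad \cN(f)=\mathrm{P.V.}\int_{\R^d}\frac{\alpha\cdot\nabla_x\Delta_\alpha f}{\langle\Delta_\alpha f\rangle^{d+1}}\frac{d\alpha}{|\alpha|^d},
\end{equation}
where $\delta_\alpha f(x)=f(x)-f(x-\alpha)$, $\Delta_\alpha f=\delta_\alpha f/|\alpha|$ and $\langle a\rangle=(1+a^2)^{1/2}$. The force does not depend on the unknown. The equation is preserved by the scaling
\[
f\mapsto\lambda^{-1}f(\lambda t,\lambda x),\qquad \Phi\mapsto\Phi(\lambda t,\lambda x).
\]
Thus $\dot W^{1,\infty}$ and $\dot H^{1+\frac d2}$ are critical for the interface, and $L^\infty_{t,x}$ is critical for the force.

Much is known when $\Phi=0$. For local well-posedness in subcritical spaces we refer to \cite{CG,CGSV,Mat,NP,MP}. The critical space $\dot H^{3/2}(\R)$ is treated in \cite{CL,AN}. Chen, Nguyen and Xu \cite{CNX} solved the Cauchy problem for arbitrary data in $L^2\cap\dot C^1$, and drew attention to the case of large data in $\dot W^{1,\infty}$. They proved that two Lipschitz solutions with the same data coincide if one of them is the sum of a smooth function and a function of small slope.

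For Lipschitz data, global weak solutions were constructed for slope less than one in \cite{CCGS}, and for monotone data by Deng, Lei and Lin \cite{DLL}. Cameron \cite{Cam1} obtained global smooth solutions when $(\sup f_0')(\sup(-f_0'))<1$, with uniqueness for $C^{1,\epsilon}$ data; see also \cite{XCCHN}. For $d=2$ he proved a comparison principle when the slope is less than $1/\sqrt5$ \cite{Cam2}. Steep graphs can turn over \cite{CCFGL} and later lose smoothness \cite{CCFG}. Convex integration yields non-unique weak solutions of the porous media equation \cite{CFG,Sz,CCF}, but these are not described by a sharp stable interface. Forced problems have mainly been studied in connection with traveling waves; see \cite{NS} and its references.

The uniqueness theorems above use smallness or continuity of the slope. To our knowledge it was not known whether uniqueness can fail for smooth stable graphs whose slope is merely bounded as $t\to0$. Our main result is that it does fail for \eqref{E1}. In the statement, $\partial^\beta$ denotes a derivative in $(t,x)$.

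\begin{theorem}\label{main}
There is an absolute constant $L_0$ with the following property. For all integers $d\ge1$ and $N\geq1$ there exist a force $\Phi$ and a family $(f^b)_{b\in[0,1]}$ of solutions of \eqref{E1}, all smooth on $(0,1]\times\R^d$, such that
\begin{equation}\label{force}
|\partial^\beta\Phi(t,x)|\le C_\beta\, t^{-|\beta|}\Big(1+\frac{|x|}{t}\Big)^{-d-1},
\end{equation}
\begin{equation}\label{sol}
\|\nabla f^b(t)\|_{L^\infty}\le L_0,\qquad \|\partial^\beta f^b(t)\|_{L^p}\le C_\beta\,t^{1+\frac dp-|\beta|}
\end{equation}
for every $\beta$ and $2\le p\le\infty$. In particular every $f^b$ is Lipschitz on $[0,1]\times\R^d$ and has initial data zero. If $b\ne b'$, then $f^b(t)\neq f^{b'}(t)$ for every $t\in(0,1]$, although
\begin{equation}\label{close}
\|\partial^\beta (f^b-f^{b'})(t)\|_{L^p}\le C_\beta\,t^{N+1+\frac dp-|\beta|}.
\end{equation}
\end{theorem}

\begin{remark}
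The interfaces remain graphs, and the Rayleigh--Taylor condition holds uniformly. There is no mixing. Since the solutions are smooth for $t>0$ and continuous in $L^2$, they all satisfy the energy balance with equality.
\end{remark}

\begin{remark}
The force is essential to our proof, and the constants in \eqref{force} are large. We do not decide whether Lipschitz solutions are unique when $\Phi=0$. The theorem does show that this cannot be proved from the equation for the difference of two solutions and bounds such as \eqref{sol} alone, because the force cancels in that equation.
\end{remark}

Interpolating in \eqref{force} and \eqref{sol} gives the following.

\begin{corollary}
Uniqueness for \eqref{E1} fails in the class
\[
C([0,1];L^2)\cap L^\infty\big(0,1;\dot W^{1,\infty}\cap\dot H^{1+\frac d2}\cap \mathcal L^{1,1}\big),\qquad \|f\|_{\mathcal L^{1,1}}=\||\xi|\hat f\|_{L^1},
\]
with zero data and a force in $L^\infty_{t,x}\cap L^1_tC^\gamma_x\cap L^1_tH^s_x$ for all $0<\gamma<1$ and $s<1+\frac d2$.
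\end{corollary}

The cause is a large slope that is discontinuous at $t=0$, and not the roughness of the force as such. Indeed, the known uniqueness criteria survive the addition of any force. We record a version of them for comparison; it is a variant of results in \cite{Cam2,CNX}.

\begin{proposition}\label{unique}
Let $f,\bar f\in C([0,T];L^2)\cap C^1((0,T];H^\infty)$ solve \eqref{E1} with the same force, and let $|\nabla f|,|\nabla\bar f|\le L$. Suppose that $(2d+1)L^2\le1$, or that $\nabla f(t)$ and $\nabla\bar f(t)$ have a modulus of continuity independent of $t$. Then
\[
\|(f-\bar f)(t)\|_{L^2}\le e^{Ct}\|(f-\bar f)(0)\|_{L^2}.
\]
\end{proposition}

The proof of Theorem \ref{main} rests on an instability of stable interfaces. Linearize $\cN$ at the fast wave $M\cos(x_1-\omega t)$. As $\omega\to\infty$ the linearized operator averages to a Fourier multiplier $m(D)$. We compute $m$ and find that it is positive at some frequencies when $M$ is large. The positivity comes from the interaction of points of the graph that lie at the same height, a whole number of periods apart. A perturbation amplified in this way is next moved to a lower frequency by a short pulse of a second wave. It can then be amplified again at a larger scale. Infinitely many such steps fit in a finite time, and they make a perturbation grow out of nothing.

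The plan of deriving non-uniqueness from an instability in scale-invariant variables is due to Jia and \v Sver\'ak \cite{JS}. It was carried out with a force by Vishik \cite{Vis} for the Euler equations and by Albritton, Bru\'e and Colombo \cite{ABC} for the Navier--Stokes equations. Filonov and Khodunov \cite{FK} used a time-dependent forced cascade in a dyadic model. Choosing a translate of the coefficients, so that a given Fourier matrix element is not cancelled, is a device we know from Rowan's work on dynamos \cite{Row}. The passage from linear to nonlinear growth is in the spirit of Guo and Strauss \cite{GS}. We do not use an unstable eigenvalue. The background is instead chosen step by step so as to preserve a cone of growing perturbations.

The paper is arranged as follows. The remainder of this section contains the linearized equation and our notation. Section \ref{sec2} gives estimates that do not depend on how fast the background moves. Section \ref{sec3} constructs one step of the cascade. Theorem \ref{main} is proved in Section \ref{sec4} and Proposition \ref{unique} in Section \ref{sec5}. The appendix contains the two explicit Fourier computations.

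\subsection{Linearization}
Integrals in $\alpha$ are taken over $\R^d$, as principal values where necessary. Let $F$ be smooth and bounded with bounded derivatives. Put
\[
\varrho_F=\big(|\alpha|^2+(\delta_\alpha F)^2\big)^{1/2},\qquad G(a)=\int_0^a\langle s\rangle^{-d-1}ds .
\]
We use the two standard expressions (see \cite{CNX})
\begin{equation}\label{forms}
\cN(F)=\dv\int G(\Delta_\alpha F)\frac{\alpha\,d\alpha}{|\alpha|^d}=\int\frac{\alpha\cdot\nabla F-\delta_\alpha F}{\varrho_F^{d+1}}\,d\alpha .
\end{equation}
Differentiating each of them, we find that the derivative of $\cN$ at $F$ is
\begin{equation}\label{lin}
L_Fg=\dv\int K_F\,\delta_\alpha g\,d\alpha=\int\big(K_F\cdot\nabla g-J_F\,\delta_\alpha g\big)\,d\alpha,
\end{equation}
where
\begin{equation}\label{KJ}
K_F=\frac{\alpha}{\varrho_F^{d+1}},\qquad J_F=\frac1{\varrho_F^{d+1}}+(d+1)\frac{\delta_\alpha F\,(\alpha\cdot\nabla F-\delta_\alpha F)}{\varrho_F^{d+3}} .
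\end{equation}
As a function of $x$ and $x'=x-\alpha$, the kernel $K_F$ is antisymmetric, and $J_F=-\dv_xK_F$. With constants depending on $\|F\|_{W^{2,\infty}}$,
\begin{equation}\label{ker}
|J_F|\lesssim|\alpha|^{-d-1},\qquad |J_F-\varrho_F^{-d-1}|\lesssim|\alpha|^{-d},\qquad \Big|K_F-\frac{\alpha}{|\alpha|^{d+1}}\Big|\lesssim|\alpha|^{-d-2}.
\end{equation}
The first bound uses only $\|\nabla F\|_{L^\infty}$. Since $\varrho_F\lesssim|\alpha|$, we also have
\begin{equation}\label{Jpos}
J_F\gtrsim|\alpha|^{-d-1}\quad\text{for }|\alpha|\text{ small}.
\end{equation}
If $F$ solves \eqref{E1}, then $F+g$ solves it with the same force exactly when
\begin{equation}\label{diff}
\partial_tg=\cN(F+g)-\cN(F)=\int_0^1L_{F+sg}\,g\,ds .
\end{equation}
Any $F$ solves \eqref{E1} for some force. Our task is therefore to find $F$ such that \eqref{diff} has nonzero solutions with zero data.

\subsection{Notations}
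We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\R^d)$. We denote by $\Pi_E$ the Fourier projection onto a set $E$, and by $\mathbf e_1$ the first basis vector. Linear operators are extended to complex functions by linearity. We fix $s_0=d+6$.

A \emph{background} is a smooth real function $F$ on $[0,T]\times\R^d$. A family of backgrounds is \emph{bounded} if the functions and each of their spatial derivatives are bounded uniformly over the family. Nothing is assumed about time derivatives. The notation $a\lesssim b$ means $a\le Cb$, with $C$ depending on the quantities indicated in the context.

\section{A priori estimates}\label{sec2}

Throughout this section $T\ge1$, and the backgrounds belong to a fixed bounded family. Constants depend on $d$, $T$, the family and the number of derivatives involved.

\subsection{Estimate of the $L^2$ norm}

\begin{lemma}\label{garding}
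For real $g\in H^\infty$,
\begin{equation}\label{form}
(L_Fg,g)=-\frac12\iint J_F\,(\delta_\alpha g)^2\,d\alpha\,dx\le-c\|g\|_{H^{1/2}}^2+C\|g\|^2,
\end{equation}
where $c,C>0$ depend only on $d$ and $\|F\|_{W^{2,\infty}}$.
\end{lemma}

\begin{proof}
Use the first formula in \eqref{lin}, integrate by parts, and symmetrize in $x,x'$. This gives
\begin{align*}
(L_Fg,g)&=-\frac12\iint K_F\cdot\big(\nabla g(x)+\nabla g(x')\big)\big(g(x)-g(x')\big)\,dx\,dx'\\
&=-\frac14\iint K_F\cdot(\nabla_x-\nabla_{x'})\big(g(x)-g(x')\big)^2dx\,dx' .
\end{align*}
Integrate by parts once more on $\{\epsilon<|x-x'|<1/\epsilon\}$. The boundary terms are $O(\epsilon)$, and the identity follows from $J_F=-\dv_xK_F$ and antisymmetry. For the inequality, use \eqref{Jpos} for small $\alpha$ and \eqref{ker} for the rest.
\end{proof}

In particular, if $\partial_tw=L_Fw+r$, then
\begin{equation}\label{duh}
\|w(t)\|\lesssim\|w(0)\|+\int_0^t\|r(s)\|\,ds .
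\end{equation}

\subsection{Estimate of the higher norms}

\begin{lemma}\label{comm}
Let $g\in H^\infty$ and let $\partial^\beta$ be a spatial derivative of order $s\geq1$. Then
\begin{equation}\label{c1}
\|[\partial^\beta,L_F]g\|\lesssim\|g\|_{H^{s+1/2}},\qquad \|L_Fg\|\lesssim\|g\|_{H^2},\qquad \|L_Fg\|_{H^2}\lesssim\|g\|_{H^4}.
\end{equation}
If $s\ge s_0$, then, with a constant that also depends on an upper bound for $\|g\|_{H^{s-1}}$,
\begin{equation}\label{c2}
\big\|\partial^\beta\big(\cN(F+g)-\cN(F)\big)-L_{F+g}\partial^\beta g\big\|\lesssim\|g\|_{H^{s+1/2}} .
\end{equation}
If $\|g\|_{H^{s_0}}\le1$, then
\begin{equation}\label{c3}
\|\cN(F+g)-\cN(F)-L_Fg\|\lesssim\|g\|_{H^{s_0}}^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\|\Delta_\alpha h\|\lesssim\min(|\alpha|^{-\frac12},|\alpha|^{-1})\|h\|_{H^{1/2}},\qquad \|\Delta_\alpha h\|_{L^\infty}\lesssim\min(1,|\alpha|^{-1})\|h\|_{W^{1,\infty}}.
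\]
For $j\ge2$ and bounded $a(x,\alpha)$, Minkowski's inequality therefore gives
\begin{equation}\label{multi}
\Big\|\int a\prod_{i=1}^j\Delta_\alpha h_i\,\frac{d\alpha}{|\alpha|^{d-1}}\Big\|\lesssim\|a\|_{L^\infty}\|h_1\|_{H^{1/2}}\prod_{i=2}^j\|h_i\|_{W^{1,\infty}} .
\end{equation}
Apply the chain rule to the first expression in \eqref{forms}, and Taylor's formula to the derivatives of $G$, all of which are bounded. The functions in the first bound of \eqref{c1}, in \eqref{c2} and in \eqref{c3} become finite sums of integrals of the form \eqref{multi}. Each $h_i$ is a derivative of $F$ or of $g$, possibly of order zero, and at least one is a derivative of $g$. Take for $h_1$ the highest derivative of $g$.

In \eqref{c1} and \eqref{c2} the order of $h_1$ is at most $s$. In \eqref{c2} any other derivative of $g$ has order at most $(s+1)/2$. Its $W^{1,\infty}$ norm is then controlled by $\|g\|_{H^{s-1}}$, since $s>d+5$. In \eqref{c3} at least two factors come from $g$, and all have order at most one. This proves the three estimates.

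For the second bound of \eqref{c1} use the last formula in \eqref{lin}. When $|\alpha|\le1$ write the integrand as
\begin{equation}\label{split}
\varrho_F^{-d-1}(\alpha\cdot\nabla g-\delta_\alpha g)-(J_F-\varrho_F^{-d-1})\delta_\alpha g .
\end{equation}
When $|\alpha|\ge1$ subtract the odd kernel $\alpha|\alpha|^{-d-1}$ from $K_F$. Then apply \eqref{ker} and Minkowski's inequality. The third bound follows from the first two.
\end{proof}

\begin{proposition}\label{flow}
\textup{(a)} For $g_0\in H^\infty$ the equation $\partial_tg=L_Fg$ has a unique solution $g(t)=U_F(t)g_0$ in $C([0,T];H^\infty)$. For every integer $s\ge0$,
\begin{equation}\label{bounds}
\sup_{t\le T}\|g(t)\|_{H^s}\lesssim\|g_0\|_{H^s},\qquad \|g(T)\|_{H^s}\lesssim\|g_0\| .
\end{equation}

\textup{(b)} There is $\delta>0$ such that, for $g_0\in H^\infty$ with $\|g_0\|_{H^{s_0}}\le\delta$, equation \eqref{diff} has a unique solution $g\in C([0,T];H^\infty)$. It satisfies \eqref{bounds} for $s\ge s_0$. For $s>s_0$ the first constant also depends on an upper bound for $\|g_0\|_{H^{s-1}}$. The map $S_F:g_0\mapsto g(T)$ is Lipschitz in the $L^2$ norm, and
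\begin{equation}\label{rem}
\|S_F(g_0)-U_F(T)g_0\|_{H^{s_0}}\lesssim\|g_0\|_{H^{s_0}}^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
We prove (b). Part (a) is the same, with \eqref{c1} in place of \eqref{c2} and no smallness. While $\|g\|_{H^{s_0}}\le1$, Lemma \ref{garding} gives $\|g(t)\|\lesssim\|g_0\|$. Together with \eqref{c2} it also gives
\[
\frac d{dt}\|g\|_{H^s}^2+c\|g\|_{H^{s+1/2}}^2\lesssim\|g\|_{H^s}\|g\|_{H^{s+1/2}},\qquad s\ge s_0 .
\]
By interpolation and Young's inequality, with a smaller $c$,
\begin{equation}\label{energy}
\frac d{dt}\|g\|_{H^s}^2+c\|g\|_{H^{s+1/2}}^2\lesssim\|g_0\|^2 .
\end{equation}
For $s=s_0$ and $\delta$ small this keeps $\|g\|_{H^{s_0}}$ below $1$. The first bound in \eqref{bounds} follows by induction on $s$.

The same estimates hold when the equation and the data are projected on $\{|\xi|\le n\}$. The projected equation is an ordinary differential equation in $L^2$, and $n\to\infty$ yields a solution. Uniqueness and the Lipschitz bound follow from Lemma \ref{garding} applied to the difference of two solutions.

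By interpolation in \eqref{energy}, the function $E=\|g\|_{H^s}^2/\|g_0\|^2$ satisfies $E'+cE^{1+\frac1{2s}}\le C$. Hence $E(t)\lesssim1+(t-t')^{-2s}$ for $t>t'$, with a constant depending on $\sup_{[t',T]}\|g\|_{H^{s-1}}$. Induction on $s$ shows that $\|g(t)\|_{H^s}\le C_{s,\epsilon}\|g_0\|$ for $t\ge\epsilon$. This includes the second bound in \eqref{bounds}.

Finally let $w=g-U_Fg_0$. By \eqref{duh} and \eqref{c3}, $\|w(T)\|\lesssim\|g_0\|_{H^{s_0}}^2$. By \eqref{bounds}, $\|w(T)\|_{H^{2s_0}}\lesssim\|g_0\|$. Interpolation gives \eqref{rem}.
\end{proof}

For a background $\psi$ independent of time we write $e^{tL_\psi}=U_\psi(t)$. The operators $U_F(t)$ extend to $L^2$, and $U_0(t)$ is a contraction there by \eqref{form}.

\subsection{Localization}

\begin{lemma}\label{local}
Let $\zeta$ be smooth and bounded with $\nabla\zeta$ compactly supported, and let $\zeta_R=\zeta(\cdot/R)$, $R\ge4$. Suppose that $F=\tilde F$, for all times, within distance $R/4$ of the support of $\zeta_R$. Then
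\[
\|\zeta_RU_F(T)g-U_{\tilde F}(T)(\zeta_Rg)\|\lesssim_\zeta R^{-1/2}\|g\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Let $u=U_F(t)g$. By \eqref{lin},
\[
(\partial_t-L_{\tilde F})(\zeta_Ru)=\zeta_R(L_F-L_{\tilde F})u-u\,L_{\tilde F}\zeta_R-\int J_{\tilde F}\,\delta_\alpha\zeta_R\,\delta_\alpha u\,d\alpha .
\]
Only $|\alpha|\ge R/4$ contributes to the first term, so its norm is $\lesssim R^{-1}\|u\|_{H^1}$ by \eqref{ker}. We have $|\delta_\alpha\zeta_R|\lesssim\min(1,|\alpha|/R)$. With \eqref{ker} and \eqref{split} this gives $|L_{\tilde F}\zeta_R|\lesssim R^{-1}\log R$. It also bounds the norm of the last term by $CR^{-1}\log R\,\|u\|_{H^1}$. We conclude by \eqref{duh} and \eqref{bounds}.
\end{proof}

\section{Amplification of the perturbation}\label{sec3}

\subsection{An unstable average}
For $M>0$ set
\[
\bar L=\frac1{2\pi}\int_0^{2\pi}L_{M\cos(x_1-a)}\,da .
\]
This operator commutes with translations, so $\bar L=m(D)$ is a Fourier multiplier.

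\begin{proposition}\label{symbol}
The symbol $m$ is real and continuous, $m(0)=0$, and $m(\xi)\to-\infty$ as $|\xi|\to\infty$. There is $M\ge1$, independent of $d$, for which $m(\frac34\mathbf e_1)>0$.
\end{proposition}

The proof is given in the appendix. Fix such an $M$, and choose $\xi_*\ne0$ with
\[
m(\xi_*)=m_*:=\max m>0,\qquad k_*=|\xi_*| .
\]
Fix $r\in(0,1)$ and an annulus $\cK=\{r_1\le|\xi|\le r_2\}$, $0<r_1<r_2$, such that
\begin{equation}\label{band}
m\ge\tfrac34m_*\ \text{ on }B(\xi_*,r),\qquad m\le\tfrac12m_*\ \text{ outside }\cK .
\end{equation}
Fix also $\lambda\ge8$ with $\lambda r_1>k_*$. If $O$ is an orthogonal matrix, the average associated with the wave $M\cos(O\mathbf e_1\cdot x-a)$ is the multiplier $m(O^{-1}D)$.

\subsection{Lowering the frequency}
Let $\nu$ be a unit vector, $k>k_*$ and $q=(k-k_*)/2$. Consider the backgrounds
\[
\psi_\theta(x)=\sigma\cos(q\,\nu\cdot x-\theta),\qquad\theta\in[0,2\pi].
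\]

\begin{proposition}\label{shift}
There are $\sigma,\tau\in(0,1)$ with $\sigma q\le1$, and $r'\in(0,r)$, $c>0$, such that for every $g\in L^2$
\[
\max_\theta\big\|\Pi_{B(k_*\nu,r')}e^{\tau L_{\psi_\theta}}g\big\|\ge c\,\big\|\Pi_{B(k\nu,r')}g\big\| .
\]
\end{proposition}

\begin{proof}
Define
\[
E=\frac{e^{2iq\nu\cdot x}}{2\pi}\int_0^{2\pi}e^{-2i\theta}e^{\tau L_{\psi_\theta}}d\theta,\qquad E'=\frac{e^{2iq\nu\cdot x}}{2\pi}\int_0^{2\pi}e^{-2i\theta}L_{\psi_\theta}d\theta .
\]
Translating $\psi_\theta$ by $z$ replaces $\theta$ by $\theta+q\nu\cdot z$. It follows that $E$ and $E'$ commute with translations, so they are Fourier multipliers. The symbol $\ell$ of $E'$ is continuous, by \eqref{lin}, \eqref{ker} and \eqref{split}. In Lemma \ref{ell} we show that $\ell(k\nu)\neq0$ for small $\sigma>0$. Fix such a $\sigma$, and then $r'$ so that $|\ell|\ge\frac12|\ell(k\nu)|$ on $B=B(k\nu,r')$.

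By \eqref{c1}, $\|e^{\tau L_{\psi_\theta}}h-h-\tau L_{\psi_\theta}h\|\lesssim\tau^2\|h\|_{H^4}$. Taking $h=\Pi_Bg$, we obtain for small $\tau$
\[
\|\Pi_BEg\|=\|Eh\|\ge\tau\|E'h\|-C\tau^2\|h\|\ge\tfrac14\tau|\ell(k\nu)|\,\|h\| .
\]
Multiplication by $e^{2iq\nu\cdot x}$ moves the frequencies in $B(k_*\nu,r')$ onto $B$. Hence $\|\Pi_BEg\|$ is at most the maximum in the statement.
\end{proof}

Every point of the compact set $\lambda\cK$ has the form $k\nu$ with $k>k_*$. Cover $\lambda\cK$ by finitely many of the balls $B(k\nu,r')$ given by Proposition \ref{shift}. For each of them choose an orthogonal matrix $O$ with $O\xi_*=k_*\nu$. A \emph{control} is a choice of one of these balls, with its $\nu,q,\sigma,\tau,O$, and of a phase $\theta$. For $T\ge1$ we associate to a control the operator
\[
V=e^{(T-\tau)m(O^{-1}D)}\,e^{\tau L_{\psi_\theta}} .
\]

\begin{lemma}\label{model}
There are $c_1,C_1>0$, independent of $T$, such that every control satisfies
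\begin{equation}\label{up}
\|Vg\|\le C_1e^{m_*T}\|g\|,\qquad\|(1-\Pi_\cK)Vg\|\le C_1e^{m_*T/2}\|g\| .
\end{equation}
If $\|\Pi_{\lambda\cK}g\|\ge\frac12\|g\|$, then some control satisfies
\begin{equation}\label{low}
\|Vg\|\ge c_1e^{3m_*T/4}\|g\| .
\end{equation}
\end{lemma}

\begin{proof}
The operators $e^{\tau L_{\psi_\theta}}$ are uniformly bounded on $L^2$, so \eqref{up} follows from \eqref{band}. If the cover has $I$ balls, one of them satisfies $\|\Pi_{B(k\nu,r')}g\|\ge\|g\|/(2\sqrt I)$. Choose this ball, and choose $\theta$ by Proposition \ref{shift}. Since $m(O^{-1}\xi)\ge\frac34m_*$ on $B(k_*\nu,r')$, we get \eqref{low}.
\end{proof}

\subsection{A compactly supported background}
Let $\omega\ge1$. For each of the finitely many values of $\tau$, choose a smooth $\eta:[0,T]\to[0,1]$ that vanishes near $0$, $\tau$ and $T$, and equals $1$ outside a set of measure $1/\omega$. Given a control, set
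\[
F^\omega(t,x)=\begin{cases}\eta(t)\,\psi_\theta(x),&0\le t\le\tau,\\ \eta(t)\,M\cos(O\mathbf e_1\cdot x-\omega t),&\tau\le t\le T.\end{cases}
\]
Let $\chi:\R^d\to[0,1]$ be smooth, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Put
\begin{equation}\label{F}
F(t,x)=\chi(x/R)F^\omega(t,x).
\end{equation}
The functions $0$, $\psi_\theta$, $F^\omega$ and $F$, for all controls and all $\omega\ge1$, $R\geq4$, form a bounded family. The constants of Section \ref{sec2} are therefore independent of $\omega$ and $R$.

\begin{lemma}\label{average}
We have $\|U_{F^\omega}(T)g-Vg\|\lesssim_T\omega^{-1}\|g\|_{H^4}$.
\end{lemma}

\begin{proof}
Let $\mathcal L(t)$ equal $L_{\psi_\theta}$ for $t<\tau$ and $m(O^{-1}D)$ for $t>\tau$. Let $v$ solve $\partial_tv=\mathcal Lv$ with $v(0)=g$. Then $v(T)=Vg$ and $\|v(t)\|_{H^4}\lesssim\|g\|_{H^4}$. Put
\[
P(t)=\int_0^t\big(L_{F^\omega(s)}-\mathcal L(s)\big)\,ds .
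\]
If $\eta$ were identically $1$, the integrand would vanish for $s<\tau$, and would be $2\pi/\omega$-periodic with mean zero for $s>\tau$. By \eqref{c1} and the choice of $\eta$, the norm of $P(t)$ is thus $O(1/\omega)$, both from $H^2$ to $L^2$ and from $H^4$ to $H^2$. The function $w=U_{F^\omega}(t)g-v-Pv$ vanishes at $t=0$ and solves
\[
\partial_tw=L_{F^\omega}w+L_{F^\omega}Pv-P\mathcal Lv .
\]
The lemma follows from \eqref{duh}.
\end{proof}

We now combine the evolution with the rescaling $\cD u=\lambda^{-1}u(\lambda\,\cdot)$. For $\Lambda_1,\Lambda_2,R>0$ define the norm and the cone
\begin{gather*}
\tn g=\|g\|+\Lambda_1\|g\|_{L^2(|x|>R/2)}+\Lambda_2^{-1}\|g\|_{H^{s_0}},\\
\mathcal C=\big\{g\in H^\infty\text{ real}:\ \tn g\le3\|g\|,\ \ \|\Pi_{\lambda\cK}g\|\ge\tfrac12\|g\|\big\}.
\end{gather*}
Fix a real Schwartz function $h_0\ne0$ with $\hat h_0$ supported in $\lambda\cK$.

\begin{proposition}\label{step}
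Given $N$, there are $T,\Lambda_1\ge4$, parameters $\Lambda_2,R,\omega$, and numbers $A\ge\lambda^N$, $B\ge1$ with $A^{3/2}\ge2B$, such that $h_0\in\mathcal C$ and the following hold.
\begin{enumerate}
\item For every control, the background \eqref{F} satisfies $|\nabla F|\le M+1$ and
\[
\tn{\cD U_F(T)g}\le B\tn g\quad\text{for all }g\in H^\infty .
\]
\item For every $g\in\mathcal C$ there is a control with
\[
\cD U_F(T)g\in\mathcal C,\qquad\|\cD U_F(T)g\|\ge A\|g\| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\vartheta=\lambda^{-1-d/2}$ and set
\[
A_0=c_1e^{3m_*T/4}-3,\qquad A=\vartheta A_0,\qquad B=\vartheta\big(C_1e^{m_*T}+3\big).
\]
Since $\frac32\cdot\frac34>1$, we can fix $T\geq4$ so large that $A\ge\lambda^N$, $B\ge1$, $A^{3/2}\ge2B$ and
\begin{equation}\label{A0}
A_0\ge2\big(C_1e^{m_*T/2}+3\big).
\end{equation}
Write $U=U_F(T)$ and $U^\omega=U_{F^\omega}(T)$. By \eqref{bounds} there is $\Lambda_1\ge4$, independent of $R$, $\omega$ and the control, such that
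\[
\|Ug\|_{H^{s_0}}+\|U^\omega g\|_{H^{s_0}}\le\Lambda_1\|g\| .
\]
Take $\Lambda_2=\lambda^{s_0}\Lambda_1+\|h_0\|_{H^{s_0}}/\|h_0\|$. For $R$ large we then have $h_0\in\mathcal C$ and $|\nabla F|\le M+1$.

Choose $0\le\zeta\le1$ equal to $1$ for $|x|\le\frac12$ and to $0$ for $|x|\ge\frac34$. By Lemma \ref{local}, both $U(\zeta_Rg)$ and $U^\omega(\zeta_Rg)$ are within $CR^{-1/2}\|g\|_{H^1}$ of $\zeta_RU^\omega g$. Splitting $g=\zeta_Rg+(1-\zeta_R)g$ and using Lemma \ref{average}, we get
\[
\|Ug-Vg\|\le\Lambda_1\|g\|_{L^2(|x|>R/2)}+C(R^{-1/2}+\omega^{-1})\|g\|_{H^{s_0}} .
\]
Next apply Lemma \ref{local} with $\tilde F=0$ and a cutoff equal to $0$ for $|x|\le3$ and to $1$ for $|x|\ge4$. Since $U_0(T)$ is a contraction,
\[
\|Ug\|_{L^2(|x|>4R)}\le\|g\|_{L^2(|x|>3R)}+CR^{-1/2}\|g\|_{H^1}.
\]
The constants $C$ do not depend on $R$ or $\omega$. We fix $R$ and $\omega$ so large that
\begin{equation}\label{err}
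\|Ug-Vg\|\le\tn g,\qquad \Lambda_1\|Ug\|_{L^2(|x|>4R)}\le\tn g .
\end{equation}

Since $\lambda\ge8$, the rescaling satisfies
\[
\|\cD u\|=\vartheta\|u\|,\quad \|\cD u\|_{L^2(|x|>R/2)}\le\vartheta\|u\|_{L^2(|x|>4R)},\quad\|\cD u\|_{H^{s_0}}\le\vartheta\lambda^{s_0}\|u\|_{H^{s_0}} .
\]
Together with \eqref{err} and the choice of $\Lambda_2$, this gives
\begin{equation}\label{three}
\tn{\cD Ug}\le\vartheta\big(\|Ug\|+2\tn g\big).
\end{equation}
Assertion (1) now follows from \eqref{up} and \eqref{err}.

Let $g\in\mathcal C$ and choose the control as in \eqref{low}. By \eqref{err}, $\|Ug\|\ge A_0\|g\|$, which is the required growth. By \eqref{up}, \eqref{err} and \eqref{A0},
\[
\|(1-\Pi_\cK)Ug\|\le\big(C_1e^{m_*T/2}+3\big)\|g\|\le\tfrac12\|Ug\| .
\]
Hence $\|\Pi_{\lambda\cK}\cD Ug\|\ge\frac12\|\cD Ug\|$. Finally $A_0\ge3$, so \eqref{three} gives
\[
\tn{\cD Ug}\le\|\cD Ug\|+6\vartheta\|g\|\le3\|\cD Ug\|.
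\]
Thus $\cD Ug\in\mathcal C$.
\end{proof}

\section{Completion of the proof of Theorem \ref{main}}\label{sec4}

\begin{proof}
Fix the parameters of Proposition \ref{step}. From now on constants may depend on them. Starting from $h_0$, that proposition provides backgrounds $F_0,F_1,\dots$ of the form \eqref{F} such that
\[
h_{j+1}:=\cD U_{F_j}(T)h_j\in\mathcal C,\qquad\|h_{j+1}\|\ge A\|h_j\| .
\]

\emph{Step 1: finitely many nonlinear steps.}
Let $n\ge1$ and $0\le a\le a_0$, where $a_0$ is small and independent of $n$. Define
\[
g_0=\frac{a\,h_0}{\|h_n\|},\qquad g_{j+1}=\cD S_{F_j}(g_j),\qquad e_j=g_j-\frac{a\,h_j}{\|h_n\|}.
\]
By \eqref{rem} there is $C_2$ such that $\tn{\cD S_{F_j}(g)-\cD U_{F_j}(T)g}\le C_2\tn g^{3/2}$ whenever $\Lambda_2\tn g\le\delta$. Choose $a_0$ with $4\Lambda_2a_0\le\delta$ and $16C_2a_0^{1/2}\le\frac14$. We claim that for $0\le j\le n$
\begin{equation}\label{ind}
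\tn{e_j}\le16C_2a^{3/2}A^{\frac32(j-n)},\qquad\tn{g_j}\le4aA^{j-n}.
\end{equation}
The first inequality implies the second, because $\tn{h_j}\le3\|h_j\|\le3A^{j-n}\|h_n\|$. It holds for $j=0$. If it holds for some $j<n$, then $g_{j+1}$ is defined and
\[
\tn{e_{j+1}}\le B\tn{e_j}+C_2\tn{g_j}^{3/2}\le(16B+8)\,C_2a^{3/2}A^{\frac32(j-n)} .
\]
Since $16B+8\le32B\le16A^{3/2}$, the claim follows by induction.

As $h_n\in\mathcal C$ and $\Lambda_1\ge4$, we have $\|h_n\|_{L^2(|x|<R)}\ge\frac12\|h_n\|$. By \eqref{ind}, $\|g_n\|_{L^2(|x|<R)}\ge a/4$. The function $g_n$ depends continuously on $a$ in $L^2$ and vanishes for $a=0$. So for every $b\in[0,1]$ we can choose $a=a(n,b)$ with
\begin{equation}\label{b}
\|g_n\|_{L^2(|x|<R)}=a_0b/4 .
\end{equation}

Let $\tilde g_j$ be the solution of \eqref{diff} on $[0,T]$ with background $F_j$ and data $g_j$. For every $s$ we have $\|g_j\|_{H^s}\lesssim_sA^{j-n}$. For $j\ge1$ this follows from \eqref{ind} and the second bound in \eqref{bounds}, and for $j=0$ from the choice of $h_0$. The first bound in \eqref{bounds} extends it to $\tilde g_j(t)$. Since $\omega$ is now fixed, all derivatives of the $F_j$ in $(t,x)$ are uniformly bounded. Time derivatives of $\tilde g_j$ are therefore estimated by differentiating \eqref{diff} and using \eqref{c1} and \eqref{multi}. We obtain
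\begin{equation}\label{gj}
\|\partial^\beta\tilde g_j(t)\|_{L^p}\lesssim_\beta A^{j-n},\qquad2\le p\le\infty .
\end{equation}
Moreover $\|\tilde g_j(t)\|_{H^{s_0}}\lesssim a_0$, so we may assume that $|\nabla\tilde g_j|\le1$.

\emph{Step 2: gluing.}
For integers $i\le0$ put $t_i=\lambda^iT/(\lambda-1)$, so that $t_{i+1}-t_i=\lambda^iT$. For $-n\le i\le-1$ and $t\in[t_i,t_{i+1}]$ define
\[
F^{(n)}(t,x)=\lambda^iF_{n+i}\Big(\frac{t-t_i}{\lambda^i},\frac x{\lambda^i}\Big),\qquad g^{(n,b)}(t,x)=\lambda^i\tilde g_{n+i}\Big(\frac{t-t_i}{\lambda^i},\frac x{\lambda^i}\Big).
\]
The function $F^{(n)}$ vanishes near each $t_i$, so it is smooth. It does not depend on $b$. The definition of $\cD$ makes $g^{(n,b)}$ continuous at each $t_i$. By scaling, $g^{(n,b)}$ solves \eqref{diff} with background $F^{(n)}$ on $[t_{-n},t_0]$, and hence it is smooth there. From \eqref{gj} and $A\ge\lambda^N$ we get, uniformly in $n$ and $b$,
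\begin{gather}
|\nabla F^{(n)}|\le M+1,\qquad|\partial^\beta F^{(n)}|\lesssim_\beta t^{1-|\beta|},\qquad F^{(n)}=0\ \text{ for }|x|\ge Ct,\label{Fn}\\
|\nabla g^{(n,b)}|\le1,\qquad\|\partial^\beta g^{(n,b)}(t)\|_{L^p}\lesssim_\beta t^{N+1+\frac dp-|\beta|}.\label{gn}
\end{gather}

\emph{Step 3: the limit.}
Along a subsequence, $F^{(n)}$ converges in $C^\infty_{\rm loc}((0,t_0]\times\R^d)$ to a function $F$ satisfying \eqref{Fn}. Define the force by
\[
\Phi=\partial_tF-\cN(F).
\]
For $|x|\le2Ct$ the bound \eqref{force} follows from \eqref{Fn} and scaling. For $|x|\ge2Ct$ it follows from \eqref{forms}, which there reads
\[
\cN(F)(t,x)=\int\frac{F(t,x')\,dx'}{\big(|x-x'|^2+F(t,x')^2\big)^{\frac{d+1}2}} .
\]

For each $b$, a further subsequence of $g^{(n,b)}$ converges in $C^\infty_{\rm loc}$ to a function $g^b$ satisfying \eqref{gn}. We may pass to the limit in the second formula of \eqref{forms} by dominated convergence, using the last bound in \eqref{ker} for large $\alpha$. Hence $f^b=F+g^b$ solves \eqref{E1}, with the same force $\Phi$ for all $b$. The estimates \eqref{sol} and \eqref{close} hold with $L_0=M+2$.

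By \eqref{b}, $\|g^b(t_0)\|_{L^2(|x|<R)}=a_0b/4$, so the functions $f^b(t_0)$ are pairwise distinct. If two solutions coincided at some time $t>0$, Proposition \ref{unique} on $[t,t_0]$ would make them coincide at $t_0$. They are therefore distinct at every positive time. A final rescaling replaces $t_0$ by $1$.
\end{proof}

\section{Uniqueness}\label{sec5}

\begin{proof}[Proof of Proposition \ref{unique}]
Let $g=f-\bar f$ and $h_s=\bar f+sg$ for $0\le s\le1$. By \eqref{diff} and \eqref{form}, for $t>0$,
\[
\frac d{dt}\|g\|^2=-\int_0^1\!\!\iint J_{h_s}(\delta_\alpha g)^2\,d\alpha\,dx\,ds .
\]
With $p=\Delta_\alpha h_s$ and $\hat\alpha=\alpha/|\alpha|$, formula \eqref{KJ} becomes
\[
J_{h_s}=\frac{1+p^2+(d+1)\,p\,(\hat\alpha\cdot\nabla h_s-p)}{|\alpha|^{d+1}\langle p\rangle^{d+3}} .
\]
The numerator is at least $1-(2d+1)L^2$. In the first case it is therefore nonnegative, and $\|g\|$ does not increase.

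In the second case there is $r_0>0$, independent of $t$ and $s$, such that $(d+1)|\hat\alpha\cdot\nabla h_s-p|\le1$ for $|\alpha|\le r_0$. Then $J_{h_s}\ge0$ for these $\alpha$. Since $|J_{h_s}|\lesssim_L|\alpha|^{-d-1}$, we get $\frac d{dt}\|g\|^2\lesssim_Lr_0^{-1}\|g\|^2$. Gronwall's inequality and continuity at $t=0$ finish the proof.
\end{proof}

\section{Appendix}

Both computations reduce to one dimension. Suppose that $F$ and $g$ depend only on $s=\nu\cdot x$. Integrating \eqref{lin} in the directions orthogonal to $\nu$ gives
\begin{equation}\label{oneD}
L_Fg=\kappa_d\,\partial_s\int_\R\frac{\alpha\,\delta_\alpha g}{\alpha^2+(\delta_\alpha F)^2}\,d\alpha,\qquad\kappa_d=\int_{\R^{d-1}}\langle|z|\rangle^{-d-1}dz,
\end{equation}
with $\kappa_1=1$.

\begin{proof}[Proof of Proposition \ref{symbol}]
Let $\bar K(\alpha)$ and $\bar J(\alpha)$ be the averages in $a$ of $K_F$ and $J_F$, for $F=M\cos(x_1-a)$. Then $\bar K$ is odd and $\bar J=-\dv_\alpha\bar K$ is even. By \eqref{lin},
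\[
m(\xi)=-\int\bar J(\alpha)\,(1-\cos\xi\cdot\alpha)\,d\alpha .
\]
The first assertions follow from \eqref{ker} and \eqref{Jpos}.

For $F=M\cos s$ and $\alpha\in\R$ we have $|\delta_\alpha F|=\gamma\,|\sin(s-\frac\alpha2)|$, where $\gamma=\gamma(\alpha)=2M|\sin\frac\alpha2|$. Also
\[
\frac1{2\pi}\int_0^{2\pi}\frac{ds}{\alpha^2+\gamma^2\sin^2s}=\frac1{|\alpha|\sqrt{\alpha^2+\gamma^2}} .
\]
Averaging \eqref{oneD} with $g=e^{iks}$ therefore gives
\begin{equation}\label{m}
m(k\mathbf e_1)=-2\kappa_dk\int_0^\infty\frac{\sin k\alpha}{\sqrt{\alpha^2+4M^2\sin^2(\alpha/2)}}\,d\alpha .
\end{equation}

Take $k=\frac34$. Under $\alpha\mapsto\alpha+4\pi$, the function $\gamma$ is unchanged and $\sin\frac{3\alpha}4$ changes sign. So the integral in \eqref{m} equals
\[
I(M)=\int_0^{4\pi}W(\alpha)\sin\frac{3\alpha}4\,d\alpha,\qquad W(\alpha)=\sum_{j\ge0}\frac{(-1)^j}{\sqrt{(\alpha+4\pi j)^2+\gamma^2}} .
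\]
The series alternates and its terms decrease in modulus. Hence
\begin{equation}\label{W}
0\le MW(\alpha)\le\frac1{2|\sin(\alpha/2)|}.
\end{equation}
Put $u_j=\langle(\alpha+4\pi j)/\gamma\rangle^{-1}$. Then
\[
\gamma W=\frac{u_0}2+\frac12\sum_{j\ge0}(u_{2j}-2u_{2j+1}+u_{2j+2})=\frac{u_0}2+O(\gamma^{-1}),
\]
because the second derivative of $\langle\cdot\rangle^{-1}$ is integrable. Consequently, for $\alpha\in(0,4\pi)$ with $\alpha\ne2\pi$,
\[
\lim_{M\to\infty}MW(\alpha)=\frac1{4|\sin(\alpha/2)|}.
\]

On $(0,\frac{4\pi}3)\cup(\frac{8\pi}3,4\pi)$ the ratio $\sin\frac{3\alpha}4/|\sin\frac\alpha2|$ is bounded. By \eqref{W}, the contribution of this set to $MI(M)$ is bounded uniformly in $M$. On $(\frac{4\pi}3,\frac{8\pi}3)$ the function $\sin\frac{3\alpha}4$ is negative. It equals $-1$ at $\alpha=2\pi$, where $1/|\sin\frac\alpha2|$ is not integrable. By Fatou's lemma the contribution of this interval tends to $-\infty$. Thus $I(M)<0$ for large $M$, and $m(\frac34\mathbf e_1)>0$. The choice of $M$ does not involve $d$.
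\end{proof}

\begin{lemma}\label{ell}
The symbol $\ell$ in the proof of Proposition \ref{shift} satisfies
\[
\ell(k\nu)=-\frac\pi2\,\kappa_d\,k_*q^2\sigma^2+O(\sigma^4)\quad\text{as }\sigma\to0 .
\]
\end{lemma}

\begin{proof}
The number $\ell(k\nu)$ is the coefficient of $e^{ik_*s}=e^{i(k-2q)s}$ in $L_\psi e^{iks}$, where $\psi=\sigma\cos qs$. In \eqref{oneD} we expand
\[
\frac\alpha{\alpha^2+(\delta_\alpha\psi)^2}=\frac1\alpha-\frac{(\delta_\alpha\psi)^2}{\alpha^3}+O\big(\sigma^4\min(|\alpha|^{-1},|\alpha|^{-5})\big).
\]
The first term does not change the frequency. The error becomes integrable after multiplication by $\delta_\alpha e^{iks}$. The coefficient of $e^{-2iqs}$ in $(\delta_\alpha\psi)^2$ is $\frac14\sigma^2(1-e^{iq\alpha})^2$. Therefore
\[
\ell(k\nu)=-\frac{i}{4}\kappa_dk_*\sigma^2\int_\R\frac{(1-e^{iq\alpha})^2(1-e^{-ik\alpha})}{\alpha^3}\,d\alpha+O(\sigma^4).
\]
Split the integrand into $\alpha^{-3}(1-e^{iq\alpha})^2$ and $-\alpha^{-3}(1-e^{iq\alpha})^2e^{-ik\alpha}$. These have simple poles at $0$, with residues $-q^2$ and $q^2$. The first decays in the upper half-plane. Since $k>2q$, the second decays in the lower half-plane. Each principal value equals $-\pi iq^2$, so the integral is $-2\pi iq^2$. This gives the formula.
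\end{proof}

\end{document}
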